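\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\defterm}[1]{\textbf{\textup{#1}}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\II}{\mathrm{II}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rm}{\operatorname{Rm}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Continuation under Constant Scalar Curvature\\
and the Local Conjectures of Bryant and Lichnerowicz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

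\begin{abstract}
We show that the local solutions of two overdetermined problems in
Riemannian geometry always continue to complete ones.
First, every piece of a submanifold with parallel mean curvature and
constant scalar curvature in a space form, of any dimension and
codimension, extends to a complete immersed submanifold.
We deduce Bryant's conjecture: a piece of a minimal hypersurface of
$S^4$ with constant scalar curvature is isoparametric.

Second, every locally harmonic manifold is locally isometric to a
complete one. Together with Szab\'o's theorem, this proves the local
Lichnerowicz conjecture for nonnegative scalar curvature in all
dimensions.
Both results come from a lower bound for the radius of analyticity that
is independent of the size of the domain. Its proof uses a maximum
principle on the space of all real formal solutions.
\end{abstract}
\tableofcontents

\section{Introduction}\label{sec:intro}
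Let $L^n$ be a submanifold of a space form of curvature $c$, with second
fundamental form $\II$. The Gauss equation gives
\begin{equation}\label{eq:gauss}
 \operatorname{Scal}=n(n-1)c+|\tr\II|^2-|\II|^2.
\end{equation}
If the mean curvature vector is parallel, then $\II$ satisfies Simons'
elliptic equation \cite{Simons}, and the scalar curvature is constant
exactly when $|\II|$ is. The curvature tensor of a harmonic manifold is
likewise a solution of an elliptic equation with constant norm.
The main rigidity theorems for these two classes assume compactness or
completeness, because their proofs integrate or locate an extremum.
The conjectures of Bryant and Lichnerowicz concern arbitrarily small
pieces, on which neither operation is available.

Our approach to both resembles an argument in Iliashenko's work on
weakly-conformal maps \cite[Theorems~B and~C]{Ili}. There, a pointwise
quadratic constraint is imposed on a homogeneous Taylor term and averaged
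over the sphere, where orthogonality of spherical harmonics produces a
sign. A maximum principle then turns the information on Taylor
coefficients into a continuation theorem. Our proof has two analogous steps for
the constraint supplied by \eqref{eq:gauss}. In our setting the first
step bounds the Taylor coefficients instead of annihilating them, and the
second has to be carried out on the space of all solutions at once.

\subsection{Continuation of submanifolds}
Write $M^N_c$ for the complete simply connected space form of dimension
$N$ and curvature $c\in\R$.

\begin{maintheorem}[Continuation under constant scalar curvature]\label{thm:A}
Let $L^n$ be connected, $n\geq2$, and let $f:L\to M^{n+m}_c$ be a smooth
isometric immersion with parallel mean curvature vector and constant
scalar curvature. Then there are a complete connected Riemannian manifold
$\widehat L^n$, a local isometry $\iota:L\to\widehat L$, and an isometric
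immersion $\widehat f:\widehat L\to M^{n+m}_c$ with the same two
properties, such that $f=\widehat f\circ\iota$.
\end{maintheorem}

Extension theorems of this kind were known under much stronger
assumptions. Wallach \cite{Wallach} treated minimal submanifolds of
spheres with constant positive sectional curvature. M\"unzner
\cite{Munzner} and Terng \cite{Terng} treated isoparametric hypersurfaces
and submanifolds. Hulin \cite{Hulin} proved an analogue for
K\"ahler--Einstein submanifolds of complex projective space.
Theorem~\ref{thm:A} asks only that the scalar curvature be constant, and
allows it to have either sign.

Chern's conjecture predicts that closed minimal hypersurfaces of
$S^{n+1}$ with constant scalar curvature realize only a discrete set of
values, see \cite{CDK,GT}. By Theorem~\ref{thm:A}, its versions for
complete hypersurfaces and for pieces are equivalent in every dimension.

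\subsection{Bryant's conjecture}
A hypersurface of a space form is \emph{isoparametric} if its principal
curvatures are constant. Following work of Peng--Terng \cite{PT} and
de Almeida--Brito \cite{AB}, Chang \cite{Chang} proved that a closed
minimal hypersurface of $S^4$ with constant scalar curvature is
isoparametric. Bryant conjectured that this holds for every piece of a
hypersurface, see \cite{Chang,GT}. Chang confirmed it when two principal
curvatures agree at some point. To our knowledge, the case of three
distinct principal curvatures has remained open.

\begin{maintheorem}[Bryant's conjecture]\label{thm:B}
Let $L^3$ be a connected minimal hypersurface with constant scalar
curvature, not assumed complete.
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item If the ambient space is $S^4$, then $L$ is isoparametric. Its image
is an open subset of an equator, of the Clifford hypersurface
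$S^1(\sqrt{1/3})\times S^2(\sqrt{2/3})$, or of Cartan's minimal
hypersurface, up to an isometry of $S^4$.
\item If the ambient space is $\R^4$, then $L$ is totally geodesic.
\end{enumerate}
\end{maintheorem}

The pointwise calculations in the proof are versions of those of
Peng--Terng and Chang. See also Cheng--Wan \cite{CW} for complete
hypersurfaces of $\R^4$. These calculations require an extremum of the
determinant of $\II$. The new ingredient is that this extremum is attained
in the class of all pieces.

\subsection{Harmonic manifolds}
A Riemannian manifold is \emph{locally harmonic} if, in normal coordinates
at each point, the volume density is a function of the radius near the
origin. The Lichnerowicz conjecture \cite{Lich} asserts that such a
manifold is flat or locally symmetric of rank one. It holds in dimensions
at most five \cite{Walker,Nik}, and fails for negative scalar curvature by
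the examples of Damek--Ricci \cite{DR}. Szab\'o \cite{Szabo} proved it for
compact simply connected manifolds. His argument uses the eigenspaces of
the Laplacian and is therefore global.

\begin{maintheorem}[Continuation of harmonic manifolds]\label{thm:C}
Every point of a connected locally harmonic manifold $L$ has a
neighborhood isometric to an open subset of a complete simply connected
harmonic manifold. If the scalar curvature is nonnegative, then $L$ is
flat or locally isometric to a compact symmetric space of rank one.
\end{maintheorem}

The examples of Damek--Ricci show that the sign condition cannot be
removed.

\subsection{Organization}
Section~\ref{sec:prelim} sets up a class of systems containing both
problems. Section~\ref{sec:radius} proves the central estimate,
Theorem~\ref{thm:estimate}. Theorems~\ref{thm:A}, \ref{thm:B},
and~\ref{thm:C} are derived from it in Sections~\ref{sec:sub},
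\ref{sec:bryant}, and~\ref{sec:harmonic}, respectively.
Open problems appear in Section~\ref{sec:questions}.

\section{Preliminaries}\label{sec:prelim}
Manifolds are smooth and have no boundary. Tensors carry the
Hilbert--Schmidt norm, and $\Delta:=\tr\nabla^2$.

\subsection{Systems of constant norm}
Fix $n\geq2$, $m\geq0$, and $S>0$. Let $V$ be a tensor product of copies
of $\R^n$ and $\R^m$, and let
\[
 \mathcal R:V\to\Lambda^2\R^n\otimes
   \bigl(\mathfrak{so}(n)\oplus\mathfrak{so}(m)\bigr),
 \qquad \mathcal Q:V\to V
\]
be $O(n)\times O(m)$-equivariant polynomial maps. We call these data a
\defterm{system of constant norm}. In Sections~\ref{sec:prelim}
and~\ref{sec:radius}, constants depend only on the system unless an index
indicates otherwise.

\begin{definition}[Solution]
A \defterm{solution} consists of a Riemannian manifold $L^n$, a Euclidean
vector bundle $E\to L$ of rank $m$ with a metric connection, and a section
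$\sigma$ of the tensor bundle of $TL$ and $E$ modeled on $V$, such that
\begin{equation}\label{eq:system}
 R=\mathcal R(\sigma),\qquad \Delta\sigma=\mathcal Q(\sigma),\qquad
 |\sigma|^2=S.
\end{equation}
Here $R$ is the curvature of $TL\oplus E$.
\end{definition}

There are two cases of interest.
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item For an immersion as in Theorem~\ref{thm:A} that is not totally
geodesic, let $E$ be the normal bundle and $\sigma=\II$. The first
equation combines the Gauss and Ricci equations. The second is Simons'
equation, and the third follows from \eqref{eq:gauss}.
\item For an Einstein manifold on which $|\Rm|$ is a nonzero constant,
let $m=0$ and $\sigma=\Rm$. The second Bianchi identity expresses
$\Delta\Rm$ as a quadratic polynomial in $\Rm$.
\end{enumerate}

\subsection{Formal solutions and normal gauge}\label{sec:formal}
In coordinates $x\in\R^n$ and local orthonormal frames, a solution is a
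tuple $u=(\theta,e,\omega,\sigma)$ of real functions. These are the
coframe matrix, its inverse, the connection coefficients of $TL\oplus E$,
and the components of $\sigma$. The conditions $e\theta=I$,
$d\theta=-\omega\wedge\theta$, and \eqref{eq:system} are given by
\defterm{differential polynomials}, that is, real polynomials in finitely
many partial derivatives of $u$. The components of each $\nabla^j\sigma$
are also differential polynomials.

A \defterm{formal solution} is a tuple $u$ of series in $\R[[x]]$
satisfying these conditions. The Taylor series of a solution at any point
is an example.

A solution is in \defterm{normal gauge} if $x$ are normal coordinates, the
frames are parallel along radial geodesics, and $\theta(0)=I$. In this
gauge the Taylor series of $\sigma$ is
\begin{equation}\label{eq:taylor}
 \sum_{j\geq0}\frac1{j!}\,\nabla^j\sigma|_0(x,\ldots,x).
\end{equation}
For $x,w\in\R^n$, put $\bar\theta(t):=\theta_{tx}(tw)$ and
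$\bar\omega(t):=\omega_{tx}(tw)$. The structure equations give Cartan's
linear system
\begin{equation}\label{eq:cartan}
 \bar\theta'=w+\bar\omega x,\qquad
 \bar\omega'=\mathcal R(\sigma(tx))(x,\bar\theta),\qquad
 \bar\theta(0)=0,\quad\bar\omega(0)=0.
\end{equation}
Hence every Taylor coefficient of $u$ is a universal polynomial in
finitely many of the tensors $\nabla^j\sigma|_0$.

Every formal solution can also be put in normal gauge. Indeed, by Borel's
theorem it is the Taylor series of smooth data satisfying
\eqref{eq:system} to infinite order at $0$, and this property is
independent of coordinates and frames.

\subsection{Commuting the Laplacian with derivatives}
For a sequence $a=(a_j)_{j\geq0}$, write $a^{*l}$ for its $l$-fold
convolution.

\begin{lemma}\label{lem:commute}
For solutions and formal solutions, $\Delta\nabla^j\sigma$ is a universal
equivariant polynomial in $\sigma,\ldots,\nabla^j\sigma$. Moreover, there
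are $C,d\geq1$ such that, for every $\rho>0$ and $j\geq0$,
\begin{equation}\label{eq:commute}
 \frac{\rho^j}{j!}|\Delta\nabla^j\sigma|
 \leq C(j+1)^2\sum_{l=1}^d(a^{*l})_j,
 \qquad a_i:=\frac{\rho^i}{i!}|\nabla^i\sigma|.
\end{equation}
For a formal solution, \eqref{eq:commute} is understood at $0$.
\end{lemma}
\begin{proof}
If $T$ has rank $q$, the Ricci identity writes $[\Delta,\nabla]T$ as a sum
of at most $C(q+1)$ contractions of $R\otimes\nabla T$ and
$\nabla R\otimes T$. Each contraction involves a bounded number of
indices, so its norm is bounded independently of $q$. Now
\[
 \Delta\nabla^j\sigma=\nabla^j\mathcal Q(\sigma)
 +\sum_{i=0}^{j-1}\nabla^i
   \bigl([\Delta,\nabla]\nabla^{j-1-i}\sigma\bigr),
\]
which proves the first assertion. The Leibniz rule and
$\sum_{i<j}\binom ib=\binom j{b+1}$ bound the sum by
\[
 C(j+1)\sum_{b=0}^j\left[\binom j{b+1}+\binom jb\right]
     |\nabla^bR|\,|\nabla^{j-b}\sigma|
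 \leq C(j+1)^2\sum_{b=0}^j\binom jb|\nabla^bR|\,|\nabla^{j-b}\sigma|.
\]
If $P$ is a homogeneous equivariant polynomial of degree $l\geq1$, the
Leibniz rule also gives
$\rho^b|\nabla^bP(\sigma)|/b!\leq C_P(a^{*l})_b$. A constant term obeys
the same bound with $l=1$, since $a_0=\sqrt S>0$. Applying this to the
homogeneous parts of $\mathcal R$ and $\mathcal Q$ gives
\eqref{eq:commute}.
\end{proof}

\section{From Taylor coefficients to a uniform radius}\label{sec:radius}
The goal of this section is the following estimate. No distance to a
boundary appears in it.

\begin{theorem}[Uniform analyticity]\label{thm:estimate}
For every system of constant norm there is $\rho_0>0$ such that
\[
 |\nabla^j\sigma|\leq\sqrt{2S}\,j!\,\rho_0^{-j}\qquad(j\geq0)
\]
at every point of every solution.
\end{theorem}

\subsection{Pointwise bounds of every order}
The model case is $\mathcal R=\mathcal Q=0$. Then $\sigma$ is a sum of
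homogeneous harmonic polynomials $H_j$. By orthogonality of spherical
harmonics, the integral of $|\sigma(r\,\cdot)|^2$ over the unit sphere is
$\sum_j\|H_j\|_{L^2}^2r^{2j}$, so constancy of the norm forces $H_j=0$ for
$j\geq1$. The coefficient of $r^{2j}$ is a positive multiple of
$\Delta^j|\sigma|^2(0)$. In general this expression consists of a positive
multiple of $|\nabla^j\sigma|^2$ and terms of lower order. The cases
$j=1,2$ are the identities of Simons and Peng--Terng, and Bryant
\cite{Bryant} used all orders on surfaces of constant curvature.

\begin{lemma}\label{lem:bounds}
There are constants $C_j$ such that $|\nabla^j\sigma|(0)\leq C_j$ for
every formal solution.
\end{lemma}
\begin{proof}
Let $\mathcal P_j$ be the algebra of invariant polynomials in
$\sigma,\ldots,\nabla^j\sigma$, and put $\mathcal P_{-1}:=\R$. For
$F\in\mathcal P_{j-1}$, the chain rule expresses $\Delta F$ through
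$\nabla^i\sigma$, $\nabla^{i+1}\sigma$, and $\Delta\nabla^i\sigma$ with
$i\leq j-1$. By Lemma~\ref{lem:commute}, $\Delta F$ agrees on all formal
solutions with a fixed element of $\mathcal P_j$.

We claim that $|\nabla^j\sigma|^2=F_j$ on all formal solutions, for some
$F_j\in\mathcal P_{j-1}$. For $j=0$ take $F_0=S$. If the claim holds for
$j$, applying $\Delta$ gives
\[
 2|\nabla^{j+1}\sigma|^2
 =\Delta F_j-2\langle\nabla^j\sigma,\Delta\nabla^j\sigma\rangle,
\]
and the right-hand side is given by an element of $\mathcal P_j$. This
proves the claim, and the bounds follow by induction.
\end{proof}

These constants may grow far faster than $j!$. We use them only to obtain
compactness. By Section~\ref{sec:formal}, each Taylor coefficient of a
formal solution in normal gauge is bounded. A coefficientwise limit of
formal solutions is a formal solution. A diagonal argument therefore shows
that, for every $\Phi\in\mathcal P_j$, the value $\Phi(0)$ attains a
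maximum over all formal solutions.

\subsection{A maximum principle for formal solutions}
A formal solution is not yet known to converge, so we cannot compare its
value at $0$ with values at nearby points. The next lemma supplies a
substitute. It combines two known tools, the Ritt--Kolchin structure
theory of differential algebras, in a form close to Tressl's
\cite{Tressl}, and the Tarski--Seidenberg principle.

\begin{lemma}[Real specialization]\label{lem:special}
Let $u\in\R[[x]]^N$ and let $F$ be a differential polynomial. Suppose that
$F(u)\ne0$ and that its lowest homogeneous term takes a positive value.
Then there is $\widetilde u\in\R[[x]]^N$ which satisfies every
differential polynomial equation satisfied by $u$, and for which
$F(\widetilde u)(0)>0$.
\end{lemma}
\begin{proof}
\emph{Step 1: describe the algebra generated by $u$.}
Order the symbols $\partial^\alpha u_i$ by $|\alpha|$, then by $i$, and
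then lexicographically by $\alpha$. Call them $y_1,y_2,\ldots$.
Differentiation preserves this order and moves each symbol to a later one.
Let $\mathcal A_l\subset\R[[x]]$ be the algebra generated by the series
$y_1,\ldots,y_l$, with $\mathcal A_0=\R$, and put
$\mathcal A:=\bigcup_l\mathcal A_l$.

Call the symbol $y_l$ \defterm{dependent} if its series is algebraic over
the fraction field of $\mathcal A_{l-1}$. By Dickson's lemma, there are
dependent symbols $y_{l_1},\ldots,y_{l_r}$ such that every other dependent
symbol is a derivative of one of them. Choose a nonzero
$P_j\in\mathcal A_{l_j-1}[T]$ of least degree with $P_j(y_{l_j})=0$. Then
$s_j:=P_j'(y_{l_j})\ne0$. If $y_l=\partial^\beta y_{l_j}$ with
$\beta\ne0$, applying $\partial^\beta$ to this equation gives
\[
 s_jy_l\in\mathcal A_{l-1},
\]
because all other symbols that occur precede $y_l$.

Put $s:=s_1\cdots s_r$, and choose $l_*\geq\max_jl_j$ such that $F$
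involves only $y_1,\ldots,y_{l_*}$. For $l>l_*$, the ring
$\mathcal A_l[1/s]$ is either equal to $\mathcal A_{l-1}[1/s]$ or a
polynomial ring in $y_l$ over it. Consequently, every $\R$-algebra
homomorphism $\mathcal A_{l_*}[1/s]\to\R$ extends to $\mathcal A[1/s]$.

\emph{Step 2: find a real homomorphism.}
Choose $v\in\R^n$ at which the lowest term of $F(u)$ is positive and that
of $s$ is nonzero. The substitution $x=\tau v$ defines a homomorphism
$\mathcal A_{l_*}[1/s]\to\R((\tau))$. Order $\R((\tau))$ by the sign of
the lowest coefficient. Then the image of $F(u)$ is positive.

The algebra $\mathcal A_{l_*}[1/s]$ is finitely presented. We have thus
solved a finite system of real polynomial equations, together with one
strict inequality, in an ordered extension of $\R$. By the
Tarski--Seidenberg principle \cite[\S4.1]{BCR}, the system has a real
solution. With Step~1, this gives a homomorphism $\chi:\mathcal A\to\R$
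with $\chi(F(u))>0$.

\emph{Step 3: recover a power series.}
By the Leibniz rule,
\[
 \mathcal T(y):=\sum_\alpha\chi(\partial^\alpha y)\frac{x^\alpha}{\alpha!}
\]
defines a homomorphism $\mathcal A\to\R[[x]]$ commuting with partial
derivatives. Set $\widetilde u:=\mathcal T(u)$. Then
$P(\widetilde u)=\mathcal T(P(u))$ for every differential polynomial $P$,
which gives both assertions.
\end{proof}

\begin{corollary}[Maximum principle]\label{cor:max}
Let $\Phi\in\mathcal P_j$. If a formal solution $u$ maximizes $\Phi(0)$
among all formal solutions, then $\Delta\Phi(0)\leq0$ for $u$.
\end{corollary}
\begin{proof}
Let $\mu$ be the maximum. If $\Delta\Phi(0)>0$, then the lowest term of
$\Phi(u)-\mu$ is a nonzero linear form or a quadratic form with positive
trace with respect to the metric at $0$. In either case it takes a
positive value. Lemma~\ref{lem:special} then gives a formal solution with
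$\Phi(0)>\mu$, a contradiction.
\end{proof}

\subsection{The factorial estimate}
We can now apply Bernstein's method without a cutoff function. Weighted
sums of the following type were used by Bando \cite{Bando} on closed
manifolds.

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Fix $K\geq1$ and $\rho>0$. Put $a_j:=\rho^j|\nabla^j\sigma|/j!$ for
$j\leq K$ and $a_j:=0$ for $j>K$. Define
\[
 \Phi:=\sum_j(j+1)^2a_j^2\in\mathcal P_K,\qquad
 \Psi:=\sum_j(j+1)^4a_j^2.
\]
Let $\mu(\rho)$ be the maximum of $\Phi(0)$ over all formal solutions.
By Lemma~\ref{lem:bounds}, $\mu$ is continuous and tends to $S$ as
$\rho\downarrow0$.

We evaluate at $0$ on a maximizing formal solution.
Corollary~\ref{cor:max} gives
\begin{equation}\label{eq:bernstein}
 \sum_{j=0}^K(j+1)^2\frac{\rho^{2j}}{j!^2}|\nabla^{j+1}\sigma|^2
 \leq\sum_{j=0}^K(j+1)^2a_j\,\frac{\rho^j}{j!}|\Delta\nabla^j\sigma|.
\end{equation}
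The left-hand side is at least
\[
 \rho^{-2}\sum_{j=1}^Kj^4a_j^2\geq\frac{\Psi-S}{16\rho^2}.
\]
For the right-hand side put $b_j:=(j+1)^2a_j$, so that
$\|b\|_{\ell^2}^2=\Psi$. If $j=j_1+\cdots+j_l$, then
$(j+1)^2\leq l^2\sum_i(j_i+1)^2$. Therefore
\[
 (j+1)^2(a^{*l})_j\leq l^3\bigl(b*a^{*(l-1)}\bigr)_j.
\]
The Cauchy--Schwarz inequality gives $\|a\|_{\ell^1}\leq2\sqrt\Phi$. By
\eqref{eq:commute} and Young's convolution inequality, the right-hand side
of \eqref{eq:bernstein} is at most $C(1+\Phi)^d\Psi$, with $C$ independent
of $K$ and $\rho$. Thus
\begin{equation}\label{eq:closing}
 \Psi-S\leq16C\rho^2\bigl(1+\mu(\rho)\bigr)^d\,\Psi.
\end{equation}

Choose $\rho_0>0$ with $16C\rho_0^2(1+2S)^d<1/2$. If $\mu(\rho)=2S$ for
some $\rho\leq\rho_0$, then $\Psi\geq2S$, so $\Psi-S\geq\Psi/2$. This
contradicts \eqref{eq:closing}. By continuity, $\mu(\rho_0)<2S$. Since $K$
is arbitrary, the estimate holds at $0$ for every formal solution, and
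hence at every point of every solution.
\end{proof}

\begin{corollary}[Uniform charts]\label{cor:charts}
There are $\rho_1,C>0$ with the following property. In normal gauge at any
point of any solution, $\theta,\omega,\sigma$ agree near $0$ with
holomorphic functions on $\{x\in\C^n:|x|<\rho_1\}$ which are bounded by
$C$ and satisfy $|\theta-I|\leq1/2$. On the real ball $B_{\rho_1}$, these
functions define a solution in normal gauge.
\end{corollary}
\begin{proof}
Apply Taylor's theorem along radial geodesics, estimating the remainder
by Theorem~\ref{thm:estimate}. It shows that $\sigma$ equals the series
\eqref{eq:taylor} near $0$. That series converges for complex $x$ with
$|x|<\rho_0$, and is bounded by $2\sqrt{2S}$ when $|x|\leq\rho_0/2$.
Solving \eqref{eq:cartan} on $0\leq t\leq1$ extends $\theta$ and $\omega$
holomorphically to $|x|<\rho_0/2$, with uniform bounds. Cauchy's estimates
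give $|\theta-I|\leq1/2$ on a smaller uniform ball. The equations and the
gauge conditions persist by the identity theorem.
\end{proof}

We call this solution on $B_{\rho_1}$ the \defterm{uniform chart} at the
given point. Its existence shows in particular that all solutions are real
analytic.

\section{Continuation of submanifolds}\label{sec:sub}
\subsection{Proof of the continuation theorem}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
The totally geodesic case is clear, so assume that $S=|\II|^2>0$.

\emph{Step 1: extend each germ by a fixed distance.}
On the uniform chart at $p\in L$, the Gauss and Ricci equations hold by
\eqref{eq:system}. Symmetry of $\sigma$, the Codazzi equation, and
$\nabla\tr\sigma=0$ hold near $0$, and hence throughout the chart. The
fundamental theorem of submanifolds gives an analytic isometric immersion
$B_{\rho_1}\to M^{n+m}_c$ with second fundamental form $\sigma$. By its
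uniqueness statement, we can arrange that this immersion agrees with
$f\circ\exp_p$ near $0$.

\emph{Step 2: take the maximal continuation.}
Consider the set of germs of embedded analytic $n$-dimensional
submanifolds of $M^{n+m}_c$. For each such submanifold, declare the set of
its germs to be open. This defines a manifold, which is Hausdorff by the
identity theorem. Sending a germ to its base point is an immersion
$\widehat f$. Let $\iota(p)$ be the germ determined by $f$ at $p$, and let
$\widehat L$ be the component containing $\iota(L)$, with the induced
metric.

By analyticity, $\widehat f|_{\widehat L}$ has parallel mean curvature and
$|\II|^2=S$. Step~1 therefore applies at every point of $\widehat L$ with
the same $\rho_1$. Each immersed ball lifts to $\widehat L$ by taking
germs. Hence every unit-speed geodesic, from every point, exists on
$[0,\rho_1)$. It follows that $\widehat L$ is complete.
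\end{proof}

\begin{corollary}
In Theorem~\ref{thm:A}, $\widehat L$ is closed if $L$ is Einstein with
positive scalar curvature, or if $L$ is minimal in the unit sphere with
$|\II|^2<n$.
\end{corollary}
\begin{proof}
Both conditions pass to $\widehat L$ by analyticity. In the second case
the shape operators are trace-free, so the Gauss equation gives
$\operatorname{Ric}\geq(n-1)(1-|\II|^2/n)$. In both cases Myers' theorem
applies.
\end{proof}

\subsection{The role of the hypotheses}
The condition on the mean curvature cannot be omitted. By Hilbert's
theorem, a surface of curvature $-1$ in $\R^3$ has no complete extension
with the same curvature.

Nor can constancy be replaced by pinching. The Bor\r{u}vka cone studied in
\cite{Ili} is minimal and has $|\II|^2=5/(3r^2)$ at distance $r$ from its
vertex. On a thin shell around $r=1$ this function is arbitrarily close to
a constant. The maximal continuation of the shell is the punctured cone,
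which is incomplete.

\section{Proof of Bryant's conjecture}\label{sec:bryant}
We examine three kinds of points: those with a repeated principal
curvature, those where $\det\II=0$, and the critical points of $\det\II$.
Corollary~\ref{cor:charts} then provides points at which to use the
results.

\subsection{The identities of Simons and Peng--Terng}
Let $L^3$ be minimal in $M^4_c$ with $c\geq0$ and with $|\II|^2$ a
positive constant. Rescale the ambient metric so that $|\II|^2=6$, and
continue to write $c$ for its curvature. For a local unit normal, let
$h_{ij}$ be the components of $\II$. Further indices denote successive
covariant derivatives. By the Codazzi equation, $h_{ijk}$ is symmetric.
The Gauss equation and the Ricci identity read
\begin{equation}\label{eq:ricci}
\begin{aligned}
 R_{ijkl}&=c(\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk})
            +h_{ik}h_{jl}-h_{il}h_{jk},\\
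 h_{ijkl}-h_{ijlk}&=E_{ijkl}:=\sum_p(h_{pj}R_{pikl}+h_{ip}R_{pjkl}).
\end{aligned}
\end{equation}
At the point under consideration, take $h_{ij}=\lambda_i\delta_{ij}$.
The $\lambda_i$ are the roots of $z^3-3z-t$, where
\[
 t:=\det h=\tfrac13\tr h^3\in[-2,2].
\]
They lie in $[-2,2]$, and they are distinct exactly when $|t|<2$. In that
case $|\lambda_i|<2$. Put
\[
 m_{ik}:=h_{iikk},\qquad Q_{kl}:=\sum_{i,j}h_{ijk}h_{ijl},\qquad
 G:=|\nabla h|^2.
\]
In this frame $E_{ijkl}=0$ unless $i\ne j$ and $\{i,j\}=\{k,l\}$, and
\begin{equation}\label{eq:m}
 m_{ik}-m_{ki}=(\lambda_i-\lambda_k)(c+\lambda_i\lambda_k).
\end{equation}
Differentiating $\tr h=0$ and $|h|^2=6$ gives
\begin{equation}\label{eq:constraints}
 \sum_ih_{iik}=\sum_i\lambda_ih_{iik}=0,\qquad
 \sum_ih_{iikl}=0,\qquad \sum_i\lambda_ih_{iikl}=-Q_{kl}.
\end{equation}
Simons' equation and $\Delta|h|^2=0$ give
\begin{equation}\label{eq:simons}
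 \Delta h=(3c-6)h,\qquad G=18(2-c).
\end{equation}
Finally, $\Delta G=0$ is the identity of Peng--Terng \cite{PT},
\[
 |\nabla^2h|^2=(6-9c)G
 +3\sum_{i,j,k}(\lambda_i^2-2\lambda_i\lambda_j)h_{ijk}^2.
\]
They state it for the unit sphere, and their derivation from
\eqref{eq:ricci} applies for every $c$. After symmetrizing and using
\eqref{eq:simons}, it becomes
\begin{equation}\label{eq:PT}
 |\nabla^2h|^2=\frac{G^2}2+\sum_{i,j,k}
 \bigl[2(\lambda_i^2+\lambda_j^2+\lambda_k^2)
       -(\lambda_i+\lambda_j+\lambda_k)^2-12\bigr]h_{ijk}^2.
\end{equation}
By \eqref{eq:simons}, $c\leq2$, and $h$ is parallel if $c=2$.
In the next three lemmas we assume $0\leq c<2$, so that $0<G\leq36$.

\subsection{Repeated principal curvatures}
For $c>0$ the following result is due to Chang \cite{Chang}.

\begin{lemma}\label{lem:double}
At every point, $|t|<2$.
\end{lemma}
\begin{proof}
Suppose not. Reversing the normal if necessary, we have
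$(\lambda_1,\lambda_2,\lambda_3)=(-1,-1,2)$ at some point. Greek indices
take the values $1,2$. By \eqref{eq:constraints}, $h_{33k}=0$ and
$3h_{33kl}=-Q_{kl}$. After rotating the first two frame vectors,
\[
 h_{111}=-h_{122}=a_1,\quad h_{112}=-h_{222}=a_2,\quad
 h_{113}=-h_{223}=b,\quad h_{123}=0.
\]
Put $X:=a_1^2+a_2^2$ and $Y:=b^2$. Then $G=4X+6Y$, and
\[
 Q_{\alpha\beta}=2(X+Y)\delta_{\alpha\beta},\qquad
 Q_{\alpha3}=2ba_\alpha,\qquad Q_{33}=2Y.
\]

\emph{Step 1: use $\Delta G=0$.}
Set $u:=-\frac23(X+Y)$ and $v_\alpha:=-\frac23ba_\alpha$.
Equations \eqref{eq:ricci}--\eqref{eq:simons} give
\[
\begin{gathered}
 h_{3333}=-\tfrac23Y,\qquad h_{333\alpha}=h_{33\alpha3}=v_\alpha,\qquad
 h_{33\alpha\beta}=u\delta_{\alpha\beta},\qquad
 h_{\alpha\beta33}=\tfrac13Y\delta_{\alpha\beta},\\
 h_{\alpha\beta\gamma3}=h_{\alpha\beta3\gamma}
 =\eta_{\alpha\beta\gamma}-\tfrac14(\delta_{\alpha\beta}v_\gamma
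   +\delta_{\alpha\gamma}v_\beta+\delta_{\beta\gamma}v_\alpha),\\
 h_{\alpha\beta\gamma\epsilon}
 =\zeta_{\alpha\beta\gamma\epsilon}
  -\tfrac u4(\delta_{\alpha\beta}\delta_{\gamma\epsilon}
   +\delta_{\alpha\gamma}\delta_{\beta\epsilon}
   +\delta_{\alpha\epsilon}\delta_{\beta\gamma}),
\end{gathered}
\]
where $\eta$ and $\zeta$ are symmetric trace-free tensors on $\R^2$.
Summing squares,
\[
 |\nabla^2h|^2=\tfrac{15}2u^2+\tfrac{10}9Y^2+7|v|^2+4|\eta|^2+|\zeta|^2.
\]
By \eqref{eq:PT}, this equals $G^2/2-60X$. Hence
\begin{equation}\label{eq:I}
 4|\eta|^2+|\zeta|^2
 =\tfrac{14}3X^2+\tfrac{128}9XY+\tfrac{122}9Y^2-60X.
\end{equation}

\emph{Step 2: use $\nabla_3\nabla_3G=0$.}
This equation says that
\begin{equation}\label{eq:33}
 \sum h_{ijk3}^2+\sum h_{ijk}h_{33ijk}
 +\sum h_{ijk}(h_{ijk33}-h_{33ijk})=0.
\end{equation}
By Step~1, the first sum is $\frac{10}9Y^2+\frac53XY+|\eta|^2$.

Differentiating $|h|^2=6$ three times gives
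\[
 3h_{33ijk}=-\sum_{p,q}(h_{pqi}h_{pqjk}+h_{pqj}h_{pqik}+h_{pqk}h_{pqij}).
\]
Thus the second sum is $-Z$, where $Z:=\sum h_{pqi}h_{jki}h_{pqjk}$.
Group the terms of $Z$ according to whether zero, one, or two of the
indices $p,q,j,k$ equal $3$. We obtain
\begin{align*}
 Z&=\bigl[4Y\zeta_{1111}-u(2X+Y)\bigr]+\tfrac83XY
       +4Y\bigl(\tfrac13Y+u\bigr)\\
  &=\tfrac43X^2+2XY-\tfrac23Y^2+4Y\zeta_{1111}.
\end{align*}

For the third sum, commuting derivatives gives
\[
 h_{ijk33}-h_{33ijk}
 =\nabla_3E_{ijk3}
 +\sum_p(h_{pj3}R_{pik3}+h_{ip3}R_{pjk3}+h_{ijp}R_{p3k3})
 +\nabla_kE_{3ij3}.
\]
We contract with $h_{ijk}$, using \eqref{eq:ricci}, $h_{33k}=0$, and
$\nabla_k(h^2)_{ij}=(\lambda_i+\lambda_j)h_{ijk}$. The three terms
contribute, respectively,
\[
 4(c-8)Y,\qquad (c-2)(4X+8Y),\qquad (c-4)G-16X.
\]
Since $c=2-G/18$, their total is
$-\frac{16}9X^2-\frac{20}3XY-6Y^2-24X-36Y$.
Equation~\eqref{eq:33} therefore becomes
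\begin{equation}\label{eq:II}
 |\eta|^2=\tfrac{28}9X^2+7XY+\tfrac{38}9Y^2+24X+36Y+4Y\zeta_{1111}.
\end{equation}

\emph{Step 3: eliminate $\eta$.}
Combining \eqref{eq:I} and \eqref{eq:II},
\[
 |\zeta|^2+16Y\zeta_{1111}+\tfrac{70}9X^2+\tfrac{124}9XY
 +\tfrac{10}3Y^2+156X+144Y=0.
\]
Since $|\zeta|^2\geq8\zeta_{1111}^2$, the first two terms have sum at
least $-8Y^2$. Hence
\begin{equation}\label{eq:double-final}
 156X+144Y\leq\tfrac{14}3Y^2.
\end{equation}
As $Y\leq G/6\leq6$, the right-hand side is at most $28Y$. This forces
$X=Y=0$, contrary to $G>0$.
\end{proof}

\subsection{Zeros and critical points of the determinant}
\begin{lemma}\label{lem:zero}
If $t=0$ at some point, then $c\leq1$.
\end{lemma}
\begin{proof}
Take $(\lambda_1,\lambda_2,\lambda_3)=(\sqrt3,0,-\sqrt3)$. By
\eqref{eq:constraints},
\[
 (h_{11k},h_{22k},h_{33k})=(1,-2,1)y_k,\qquad
 (m_{1k},m_{2k},m_{3k})=(x_k-q_k,\,-2x_k,\,x_k+q_k)
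\]
for some $x_k,y_k\in\R$, where $q_k:=Q_{kk}/(2\sqrt3)$. With $w:=h_{123}$,
\[
 G=16(y_1^2+y_3^2)+10y_2^2+6w^2,\qquad
 Q_{22}=8(y_1^2+y_3^2)+6y_2^2+2w^2\geq G/3.
\]
Put $\kappa:=2-c>0$. Since $\sum_kQ_{kk}=G=18\kappa$, there is $e\geq0$
with
\[
 q_2=\sqrt3(\kappa+2e),\qquad q:=\tfrac12(q_1+q_3)=\sqrt3(\kappa-e).
\]
Equation~\eqref{eq:m} gives $x_2-q_2+2x_1=\sqrt3c$ and
$x_2+q_2+2x_3=-\sqrt3c$. Therefore $x:=\frac12(x_1-x_3)=\sqrt3(1+e)$.
By convexity of the quadratic form $16x^2+4xq+4q^2$,
\begin{align*}
 |\nabla^2h|^2&\geq\sum_k\Bigl(m_{kk}^2+3\sum_{i\ne k}m_{ik}^2\Bigr)\\
 &=(16x_1^2+4x_1q_1+4q_1^2)+(10x_2^2+6q_2^2)+(16x_3^2-4x_3q_3+4q_3^2)\\
 &\geq32x^2+8xq+8q^2+6q_2^2\\
 &=96+24\kappa+42\kappa^2+(168+48\kappa)e+168e^2.
\end{align*}
On the other hand, \eqref{eq:PT} gives
$|\nabla^2h|^2=162\kappa^2-120\sum_ky_k^2$. It follows that
$(5\kappa+4)(\kappa-1)\geq0$, so $\kappa\geq1$.
\end{proof}

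\begin{lemma}\label{lem:critical}
At a critical point of $t$, put $\tau_k:=\nabla_k\nabla_kt$ and
$W:=3(2-c)>0$. Then
\begin{align}
 \sum_k\tau_k&=-3Wt,\label{eq:trace}\\
 \sum_k(5+\lambda_k^2)\tau_k^2-9\Bigl(\sum_k\tau_k\Bigr)^2
 &=324\,W(1-c)(4-t^2).\label{eq:hessian}
\end{align}
\end{lemma}
\begin{proof}
The $\lambda_i$ are distinct by Lemma~\ref{lem:double}. The equations
$\nabla_kt=\sum_i\lambda_i^2h_{iik}=0$ and \eqref{eq:constraints} form a
Vandermonde system, so all $h_{iik}$ vanish. Hence $h_{123}^2=G/6=W$ and
$Q_{kl}=2W\delta_{kl}$. Since $\nabla G=0$, we have $h_{123l}=0$.

Let $\{i,j,k\}=\{1,2,3\}$. Then $h_{kkij}=h_{123k}=0$ by \eqref{eq:ricci},
and \eqref{eq:constraints} gives $h_{iiij}=h_{jjij}=0$. Consequently,
\begin{equation}\label{eq:only-m}
 18W^2=|\nabla^2h|^2
 =\sum_k\Bigl(m_{kk}^2+3\sum_{l\ne k}m_{lk}^2\Bigr),
\end{equation}
where the first equality is \eqref{eq:PT}.

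Differentiating $t=\frac13\tr h^3$ twice gives
\begin{equation}\label{eq:tau}
 \tau_k=\sum_l\lambda_l^2m_{lk}-2W\lambda_k.
\end{equation}
Summing over $k$ and using \eqref{eq:simons} proves \eqref{eq:trace}.
Next multiply \eqref{eq:tau} by $\lambda_k$ and sum. Using \eqref{eq:m},
$\sum_k\lambda_km_{kl}=-2W$, and $\sum_l\lambda_l^4=18$, we find
\begin{equation}\label{eq:weighted}
 \sum_k\lambda_k\tau_k=-24W-36c+108-9t^2=36(c-1)-9t^2.
\end{equation}

Put $p_k:=(\lambda_k-\lambda_i)(\lambda_k-\lambda_j)=3(\lambda_k^2-1)$.
Solving \eqref{eq:constraints} and \eqref{eq:tau} gives
\[
 m_{kk}=\frac{\tau_k}{p_k},\qquad
 m_{ik}=\frac{\tau_k}{p_i}-\frac{2W}{\lambda_i-\lambda_j}.
\]
The discriminant is $D:=27(4-t^2)=p_k^2(\lambda_i-\lambda_j)^2$, and
\[
 (\lambda_i-\lambda_j)^2=12-3\lambda_k^2,\qquad
 \frac{p_j^{-1}-p_i^{-1}}{\lambda_i-\lambda_j}=\frac{18\lambda_k+9t}D,
 \qquad\sum_kp_k^2=81.
\]
Substitution in \eqref{eq:only-m} therefore yields
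\[
 18W^2D=6\sum_k(5+\lambda_k^2)\tau_k^2
 +216W\sum_k\lambda_k\tau_k+108Wt\sum_k\tau_k+1944W^2.
\]
By \eqref{eq:trace} and \eqref{eq:weighted},
\[
 \sum_k(5+\lambda_k^2)\tau_k^2=1296W(1-c)+324Wt^2-27W^2t^2.
\]
Subtracting $81W^2t^2$ and using $W=3(2-c)$ gives \eqref{eq:hessian}.
\end{proof}

\subsection{The extremal hypersurface}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume that $L$ is not totally geodesic, and normalize as above.
If $c=2$, then $h$ is parallel and $L$ is isoparametric. Fix $0\leq c<2$.

Let $\mathcal D$ be the set of all values of $t$, taken over all points of
all pieces of minimal hypersurfaces in $M^4_c$ with $|h|^2\equiv6$, and
over both unit normals. Then $\mathcal D=-\mathcal D$, and
$\mathcal D\subset(-2,2)$ by Lemma~\ref{lem:double}.

We claim that $\mathcal D$ is compact. Given a sequence of pointed pieces,
Corollary~\ref{cor:charts} and Montel's theorem give a subsequence whose
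uniform charts converge smoothly on compact subsets of $B_{\rho_1}$. The
limit satisfies the Gauss and Codazzi equations, $\tr h=0$, and $|h|^2=6$.
By the fundamental theorem of hypersurfaces, it is again such a piece.
This proves the claim.

Suppose that $\mathcal D\ne\{0\}$. The value $\max\mathcal D>0$ is
attained at an interior maximum of $t$ on some piece. There all $\tau_k$
are nonpositive, and by \eqref{eq:trace} they are not all zero. Since
$\lambda_k^2<4$, the left-hand side of \eqref{eq:hessian} is negative.
Hence $c>1$, and Lemma~\ref{lem:zero} gives $0\notin\mathcal D$. It
follows that $\mathcal D$ has a least positive element. This value is
attained at a local minimum of $t$, where $\sum_k\tau_k\geq0$. That
contradicts \eqref{eq:trace}.

Thus $\mathcal D=\{0\}$, and the principal curvatures are constant.
Equation~\eqref{eq:hessian} now gives $c=1$, so the case $c=0$ does not
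occur. This proves (ii) and the first assertion of (i). The list in (i) is
Cartan's classification \cite{Cartan}.
\end{proof}

\begin{remark}\label{rem:hyperbolic}
The assumption $c\geq0$ was used only after \eqref{eq:double-final}. That
inequality forces $Y\geq216/7$, and hence $c\leq-58/7$. Therefore a piece
of a minimal hypersurface in $M^4_{-1}$ with constant $|\II|^2$ has
$|\II|^2\leq21/29$. Cheng--Peng \cite{CP} obtained this bound for complete
hypersurfaces.
\end{remark}

\section{Continuation of harmonic manifolds}\label{sec:harmonic}
In the absence of an ambient space, charts of uniform size need not
assemble into a complete manifold. Kowalski's locally homogeneous spaces
\cite{Kowalski} are examples. We therefore construct the manifold
directly from one tangent space. The construction is modeled on the
description of complete harmonic manifolds by Allamigeon \cite{Allamigeon},
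see also \cite[Chapters~5 and~6]{Besse}.

We recall that a connected locally harmonic manifold is Einstein, that
$|\Rm|$ is constant, and that the germ of the radial volume density is the
same at all points \cite[Chapter~6]{Besse}. The flat case of
Theorem~\ref{thm:C} is clear, so assume that $L^n$ is not flat. Let
$\mathcal H$ be the class of connected locally harmonic $n$-manifolds with
the same density germ and the same value of $|\Rm|$ as $L$.
Corollary~\ref{cor:charts} applies to its members with a common radius
$\rho_1$, and all of them are analytic.

The Taylor coefficients of the volume density are polynomials in $\Rm$ and
its covariant derivatives. Membership in $\mathcal H$ is thus a sequence
of analytic tensor identities. A connected analytic manifold with an open
subset in $\mathcal H$ consequently belongs to $\mathcal H$.

\subsection{Continuation along a geodesic}
\begin{lemma}\label{lem:tube}
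Let $p\in L$, let $v\in T_pL$ be a unit vector, and let $T>0$. There is
$N\in\mathcal H$ containing an isometric copy of a neighborhood of $p$, in
which the geodesic $\gamma_v$ with initial vector $v$ exists on $[0,T]$.
\end{lemma}
\begin{proof}
Write the metric in Fermi coordinates $(r,y)\in\R\times\R^{n-1}$ along
$\gamma_v$. Suppose that its germ continues analytically, as a Riemannian
metric, along $[0,r_0]\times\{0\}$. The continuation belongs to
$\mathcal H$, and $(r,y)$ remain Fermi coordinates by the identity
theorem. Fermi coordinates in the uniform chart at $(r_0,0)$ continue the
metric along $[0,r_0+\rho_1/2]\times\{0\}$. After finitely many steps we
obtain the required metric on a thin neighborhood of $[0,T]\times\{0\}$.
\end{proof}

Along a unit-speed geodesic in a member of $\mathcal H$, let $J(r,s)$ be
the normal Jacobi tensor with $J(s,s)=0$ and $\partial_rJ(s,s)=I$, written
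in a parallel frame. Harmonicity, analyticity, and Lemma~\ref{lem:tube}
give
\begin{equation}\label{eq:density}
 \det J(r,s)=\vartheta(r-s)
\end{equation}
for one analytic function $\vartheta:\R\to\R$, depending only on
$\mathcal H$. The multiplicity of a conjugate point equals the order of
the corresponding zero of this determinant.

\begin{lemma}\label{lem:jacobi}
Suppose that $\ell>0$ and $\vartheta(\ell)=0$. If a normal Jacobi field
$\xi$ vanishes at $0$ and $\ell$, then $|\xi'(\ell)|=|\xi'(0)|$.
\end{lemma}
\begin{proof}
By \eqref{eq:density}, the dimension of $\ker J(s+\ell,s)$ is independent
of $s$. Hence $\xi=\xi_0$ for a smooth family $\xi_s$ of Jacobi fields
vanishing at $s$ and $s+\ell$. The Jacobi field
$\dot\xi:=\partial_s\xi_s|_{s=0}$ satisfies $\dot\xi(0)=-\xi'(0)$ and
$\dot\xi(\ell)=-\xi'(\ell)$. Evaluate the constant Wronskian
$\langle\xi',\dot\xi\rangle-\langle\xi,\dot\xi'\rangle$ at $0$ and $\ell$.
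\end{proof}

\subsection{Construction of the complete manifold}
\begin{proof}[Proof of Theorem~\ref{thm:C}]
Fix $p\in L$ and identify $T_pL$ with $\R^n$.

\emph{Step 1: continue the metric to $\R^n$.}
By Lemma~\ref{lem:tube}, the germ of $\exp_p^*g$ extends analytically to a
convex neighborhood of each segment $[0,Tv]$. These extensions agree on
overlaps, which are connected and contain $0$. They define an analytic
positive semidefinite tensor $\widehat g$ on $\R^n$, with
\[
 \det\widehat g(x)=\vartheta(|x|)^2\,|x|^{2-2n}\qquad(x\ne0).
\]
If $\vartheta$ has no positive zero, then $(\R^n,\widehat g)\in\mathcal H$.
Its radial geodesics exist for all time, so it is complete by the
Hopf--Rinow theorem. By \eqref{eq:density} it has no conjugate points, and
hence all its geodesics are lines. If its Einstein constant were
nonnegative, the splitting theorem \cite{CG} would make it flat. The
theorem is therefore proved in this case.

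Assume from now on that $\vartheta$ has a first positive zero $\ell$, of
order $d$. Then $(B_\ell,\widehat g)\in\mathcal H$.

\emph{Step 2: fiber the unit sphere by great spheres.}
For $v\in S^{n-1}$, let $K_v$ be the null space of $\widehat g$ at
$\ell v$. It has dimension $d$ and is tangent to the sphere by the Gauss
lemma. Fix $v$, take $N$ from Lemma~\ref{lem:tube} with $T>\ell$, and put
$q:=\gamma_v(\ell)$. Near $v$, the map $v'\mapsto\exp_p(\ell v')$ has
constant rank $n-1-d$ and kernel $K$. Thus $K$ is integrable. The local
image is a submanifold $P\subset N$ through $q$, and
\[
 \nu(v'):=-\gamma_{v'}'(\ell)
\]
is a unit normal to $P$, again by the Gauss lemma.

Starting from $q$ and $\nu(v)$ instead gives a submanifold $P'$ through
$p$, also of codimension $d+1$. If $v'$ lies near $v$ on the same leaf of
$K$, then $\gamma_{v'}$ joins $p$ to $q$. Its reversal meets $P'$
orthogonally at $p$. The leaf is therefore locally an open subset of the
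unit sphere of $(T_pP')^\perp$. Leaves of a foliation of a closed manifold
are complete, so every leaf is a whole great $d$-sphere.

A small transversal meets each nearby great $d$-sphere exactly once.
Hence the leaf space is a closed analytic manifold $\mathcal B$. The
subspaces $\R v\oplus K_v$ form an analytic vector bundle
$\mathcal E\to\mathcal B$ of rank $d+1$, with unit sphere bundle
$S^{n-1}$.

\emph{Step 3: close up the ball.}
For $v\in S^{n-1}\subset\mathcal E$ and $0<r<\ell/2$, identify
$rv\in\mathcal E$ with $(\ell-r)v\in B_\ell$. This glues the disc bundle
of radius $\ell/2$ in $\mathcal E$ to $B_\ell$ and produces a closed
analytic manifold $\widehat L=B_\ell\sqcup\mathcal B$. It is simply
connected, since $\mathcal B$ has codimension $d+1\geq2$. We claim that
$\widehat g$ extends to a Riemannian metric across $\mathcal B$.

Use the notation of Step~2. The map $\nu$ covers a diffeomorphism from a
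small ball $U\subset\mathcal B$ onto an open subset of $P$. Its derivative
along a fiber sends $\xi'(0)$ to $-\xi'(\ell)$, where $\xi$ is a Jacobi
field vanishing at $0$ and $\ell$. By Lemma~\ref{lem:jacobi}, $\nu$ is a
local isometry between unit $d$-spheres on each fiber. After shrinking its
domain, it is therefore the restriction of an analytic linear bundle
isometry $\overline\nu$ from $\mathcal E|_U$ to the normal bundle of $P$.

Shrink $U$ again and take $\varepsilon>0$ small. The map
$F(w):=\exp(\overline\nu w)$ is an analytic local diffeomorphism from
$\{w\in\mathcal E|_U:|w|<\varepsilon\}$ to $N$. For $v'$ near $v$,
\[
 F(rv')=\exp_p\bigl((\ell-r)v'\bigr)\qquad(0<r<\varepsilon).
\]
Thus $F^*g_N=\widehat g$ on an open subset of the connected set
$\{w\in\mathcal E|_U:0<|w|<\varepsilon\}$, and hence on all of it. The
metric $F^*g_N$ extends $\widehat g$ across $U$. These local extensions
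agree by continuity, which proves the claim.

\emph{Step 4: identify the manifold.}
The manifold $\widehat L$ is compact, simply connected, and harmonic, and
it contains a copy of a neighborhood of $p$. Szab\'o's theorem
\cite{Szabo} states that such a manifold is a compact symmetric space of
rank one. This completes the proof.
\end{proof}

\section{Further questions}\label{sec:questions}
Several nearby problems are not settled by these arguments.
\begin{enumerate}[leftmargin=2em]
\item \emph{Chern's conjecture in higher dimensions.}
Corollary~\ref{cor:charts} makes extremal points available in every
dimension. The calculations of Section~\ref{sec:bryant}, however, use that
the principal curvatures are determined by the single function $t$. We do
not prove discreteness for $n\geq4$.
\item \emph{Hyperbolic four-space.}
Remark~\ref{rem:hyperbolic} leaves the range $0<|\II|^2\leq21/29$. To
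exclude it, it would suffice to extend Lemma~\ref{lem:double} to
$c\leq-58/7$.
\item \emph{Minimal submanifolds of Euclidean space.}
Must a minimal submanifold of $\R^N$ with constant scalar curvature be
totally geodesic? By Theorems~\ref{thm:A} and~\ref{thm:estimate}, one may
assume that it is complete and that every derivative of $\II$ is bounded.
\item \emph{Einstein metrics with constant $|\Rm|$.}
Corollary~\ref{cor:charts} covers all such metrics, whereas
Section~\ref{sec:harmonic} uses harmonicity. We do not know whether each
of them is locally isometric to a complete manifold.
\end{enumerate}

\end{document}
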